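\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}

\begin{document}

\title[Irreducibility of the Hilbert scheme of space curves]{The sharp range of irreducibility of\\ the Hilbert scheme of smooth space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\HH_{d,g,3}$ be the Hilbert scheme of smooth irreducible non-degenerate curves of degree $d$ and genus $g$ in $\PP^3$. We prove that it is irreducible and generically smooth of dimension $4d$ whenever $g\le 2d-9$. This goes well beyond the Brill--Noether range, and it is optimal for every $d\ge 9$, since $\HH_{d,2d-8,3}$ is reducible. Along the way we show that in this range the general curve of any component has a general plane section and specializes to a general nodal curve on a smooth quadric.
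\end{abstract}

\maketitle

\section{Set up, conventions and preliminary results}

We work over the complex numbers. Let $\HH_{d,g,3}$ be the union of those components of the Hilbert scheme of $\PP^3$ whose general point is a smooth irreducible non-degenerate curve of degree $d$ and genus $g$, and let $\pi:\HH_{d,g,3}\dashrightarrow\mathcal M_g$ be the moduli map.

Severi asserted that $\HH_{d,g,3}$ is irreducible for $g\le d-3$, and Ein \cite{E} proved it. The result was extended to $g=d-2$ and $g=d-1$ by Keem and S.~Kim \cite{KK} and by Keem, Y.-H.~Kim and Lopez \cite{KKL}, and to $g=d$ by Iliev \cite{I} and by Keem and Y.-H.~Kim \cite{KY}. In the other direction, for $d\ge9$ the curves of type $(3,d-3)$ on a quadric form an extra component when $g=2d-8$. It has been expected that there is no extra component in lower genus; to our knowledge this conjecture goes back to Peskine. Guffroy \cite{G} verified it for $d\le 11$. We prove it for all $d$ in Theorem \ref{main}:
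\[ \HH_{d,g,3}\ \text{is irreducible for}\ 0\le g\le 2d-9 . \]

The Brill--Noether number is negative for $g>\frac43(d-3)$, so one cannot argue by showing that every component dominates $\mathcal M_g$. We use the plane section instead. In Section 2 we show that every component is generically smooth, and in Section 3 that it dominates the space of $d$ points in a plane. In Section 4 this allows us to follow the component as $\PP^3$ degenerates to a cone over a quadric, and to conclude that it contains a Severi variety of the quadric. In Section 5 we connect these Severi varieties.

Several ideas have precedents. The construction of surfaces as algebraic leaves follows \cite{BM,Bo}; foliations are applied to non-free curves in \cite{LRT}. The link between plane sections and the normal bundle is developed in \cite{Pe}, and the Koszul argument in Lemma \ref{canonical} is in the spirit of \cite{St}. The scaling argument in Section 4 is the sweeping out of the cone of \cite{Pi}. Rational curves are specialized to quadrics, by another method, in \cite{Ko}.

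In view of Ein's theorem, \emph{we assume until the proof of Theorem \ref{main} that}
\begin{equation}\label{range} d-2\le g\le 2d-9 . \end{equation}
In particular $d\ge7$.

A \emph{family of curves} in a smooth variety $X$ is an irreducible variety $B$ parametrizing, with generically finite repetition, immersions $C\to X$ of smooth curves of genus $g$ that are birational onto their images. We freely replace $B$ by an \'etale cover of an open subset, so that $T_bB\subset H^0(N)$, where $N$ is the normal bundle. We write $\omega$ for the canonical bundle of $C$ and $H$ for any pull-back of the hyperplane class; always $H\cdot C=d$. If $X$ is a threefold with $K_X=-4H$, then
\begin{equation}\label{dual}
\det N=\omega(4H),\qquad \chi(N)=4d,\qquad H^1(N(-jH))^*=H^0(N((j-4)H)).
\end{equation}

For a smooth projective surface $S$ we write $K$, $q$, $\chi$ for the canonical class, the irregularity and $\chi(\OO_S)$. Ruled means birationally ruled. In that case $h^1(T_S)-h^0(T_S)=10\chi-2K^2$. We use Kawamata--Viehweg vanishing without comment, and we recall the following consequence of the cone theorem.

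\begin{lem}\label{adj}
Let $L$ be a nef and big divisor on $S$ that is positive on every $(-1)$-curve. Then $K+L$ is nef, unless $(S,L)$ is $(\PP^2,\OO(1))$, $(\PP^2,\OO(2))$ or a scroll, that is a $\PP^1$-bundle with fibres of $L$-degree $1$.
\end{lem}

Suppose that the general member of $B$ factors through a generically finite map from a surface $S$ to a compactification of $X$. By countability these surfaces can be chosen in an algebraic family. If $\mu$ is the number of parameters on which they effectively depend, then
\begin{equation}\label{count} \dim B\le \mu+h^0(N_{C/S}). \end{equation}
Here $\deg N_{C/S}=2g-2-K\cdot C\le C^2$, and $h^0(N_{C/S})=g-1-K\cdot C$ if $N_{C/S}$ is non-special.

When $X=\PP^n$ we always contract the $(-1)$-curves of $H$-degree zero, which can only enlarge $N_{C/S}$, and we set
\[ s=H^2,\qquad \alpha=H\cdot(K+H). \]
The normal and Euler sequences give $\mu\le (n+1)h^0(S,H)-1+q+h^1(T_S)-h^0(T_S)$. If $S$ is ruled and $K+H$ is nef, then $-K^2\le 2\alpha-s$, and hence
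\begin{equation}\label{mu} \mu\le (n+1)h^0(S,H)+9+4\alpha-2s . \end{equation}

\begin{lem}\label{hopf}
Let $W$ be a finite-dimensional space of pairs of rational functions on $C$. If the $2\times2$ determinants of its elements span a space of dimension $m>0$, then $\dim W\le m+1$.
\end{lem}
\begin{proof}
Let $W_1$ be the subspace of elements proportional over $\mathbb C(C)$ to a fixed non-zero element. The determinant is a bilinear map $W_1\times W/W_1\to\mathbb C^m$ without zero divisors. By Hopf's lemma \cite[Chapter III]{ACGH}, $m\ge \dim W-1$.
\end{proof}

We next describe how surfaces will be produced. Let $B$ be a family of curves in a quasi-projective threefold $X$, let $\widetilde B\to B$ be a smooth morphism, and let $M\subset N$ be a line subbundle on the family over $\widetilde B$. After shrinking $\widetilde B$, the tangent vectors whose image lies in $H^0(M)$ form a subbundle $\FF\subset T\widetilde B$. The Lie bracket induces a skew form
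\[ c:\FF_b\times\FF_b\to H^0(N/M). \]
Near a given point choose \'etale coordinates $z,y_1,y_2$ on $X$ such that $z$ is a parameter on the curves and $M$ is spanned by $\partial_{y_1}+\theta\,\partial_{y_2}$. A vector field $v$ on $\widetilde B$ acts by differentiation at constant $z$, and it lies in $\FF$ exactly when $v(y_2)=\theta\,v(y_1)$. Therefore
\begin{equation}\label{curv} c(v,w)=v(\theta)w(y_1)-w(\theta)v(y_1). \end{equation}

\begin{lem}\label{leaf}
Let $\FF'\subset\FF$ be an involutive subbundle whose image generates a subsheaf $M'\subset M$ of positive degree. Fix a projective compactification of $X$. Then the general curve lies on an irreducible surface in it, and lifts to the minimal resolution $S$ of the normalization of this surface with $M'\subset N_{C/S}\subset M$.
\end{lem}
\begin{proof}
Let $T$ be a small piece of the leaf through a general point $b$, with curve $C$. The map from the family over $T$ to $X$ has rank at most $2$. Near a general point of $C$ it is thus a submersion onto a smooth surface germ.

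Let $A$ be ample, and filter the pull-backs of the sections of $nA$ by their order of vanishing along the fibre $C$. The leading term of a section of order $k$ is a homogeneous polynomial map $\FF'_b\to H^0(C,nA)$. By the local description it has the form $v\mapsto \varphi v^k$, with $\varphi$ a rational section of $M^{-k}(nA)$. Since $\varphi v^k$ is regular for all $v$, we have $\varphi\in H^0(M'^{-k}(nA))$. The pull-backs therefore span a space of dimension at most $\sum_k h^0(M'^{-k}(nA))=O(n^2)$, so the Zariski closure of the image is a surface.

The meromorphic map from the family over $T$ to $S$ is regular along a general fibre, and this gives the two inclusions.
\end{proof}

\section{Non-existence of obstructed components of $\HH_{d,g,3}$}

In this section we show that a large family of obstructed curves sweeps out surfaces, and we bound the dimension of such families.

\begin{lem}\label{obst}
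Let $B$ be a family of curves in a threefold with $\dim B\ge 2g+2$ and $H^1(N)\ne0$, and let $M$ be the kernel of a non-zero map $N\to\omega$, chosen algebraically over $B$. Then the general curve lies on a surface $S$ as in Lemma \ref{leaf}, with $N_{C/S}\subset M$ non-special and
\[ h^0(N_{C/S})\ge \dim B-h^0(N/M),\qquad \deg N_{C/S}\ge \dim B-1 .\]
\end{lem}
\begin{proof}
Take $\widetilde B=B$. As $h^0(N/M)\le g$, we have $\dim\FF_b\ge\dim B-h^0(N/M)\ge g+2$. By \eqref{curv} and Lemma \ref{hopf}, $c=0$. So $\FF$ is involutive and Lemma \ref{leaf} applies. A line bundle with more than $g$ sections is non-special, and Riemann--Roch gives the degree.
\end{proof}

\begin{lem}\label{bound}
Let $n=2$ or $3$, and let $B$ be a family of curves in $\PP^n$ whose general member factors through a generically finite morphism $S\to\PP^n$ with $s\ge2$. If $S$ is a scroll, let $a$ be the degree of $C$ over its base. Assume that either
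\begin{itemize}
\item[(i)] $\deg N_{C/S}\ge 4d-2$, or
\item[(ii)] $S$ is a scroll, $a\ge3$ and $N_{C/S}$ is non-special.
\end{itemize}
Then $\dim B\le 4d-5$ if $n=2$, and $\dim B\le 4d-1$ if $n=3$. Equality for $n=3$ requires $S$ to be a rational scroll with $s=2$ or $a=4$.
\end{lem}
\begin{proof}
Under (i), $N_{C/S}$ is non-special, $C$ is nef and $K\cdot C\le-18$, so $S$ is ruled. We go through the cases of Lemma \ref{adj}.

\emph{$S$ is a scroll.} Since $C^2=a(2d-as)$, (i) implies (ii). We have $-K\cdot C=2d-a(s+2q-2)$. The scroll is given by a map of degree $s$ from a curve of genus $q$ to the Grassmannian of lines. The normal sheaf of this map is globally generated, so its $h^0$ is at most its degree plus its rank. For $n=3$ this gives $\mu\le 4s+2q+1$, and \eqref{count} becomes
\[ \dim B\le 2d+g+8-6q-(a-4)(s+2q-2). \]
As $2d+g+8\le4d-1$, this settles the cases $a\ge4$ and $(a,s)=(3,2)$. If $a=3$ and $s\ge3$, adjunction gives $g\le 2d-3s+3q-2$, whence $\dim B\le 4d-2s+4-q\le 4d-2$. For $n=2$ we have $\mu\le3s+2q-1$, which is smaller by $s+2\ge4$.

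\emph{$(S,H)=(\PP^2,\OO(2))$.} From $d^2/4\ge4d-2$ we get $d\ge16$. For $n=3$ we have $\mu\le15$, so $\dim B\le 14+g+3d/2\le 4d-3$. For $n=2$ the bound drops by $6$.

\emph{$K+H$ is nef.} Set $e=(K+H)\cdot C$, so that $0\le e\le d-18$. The Hodge index theorem gives $s\le d/3$. The class $2dC-(C^2)H$ has positive square and positive degree on $C$, so it meets $K+H$ non-negatively. Thus $e\ge(2-1/d)\alpha$. It follows that $\alpha<d$, and then that $e\ge2\alpha$.

Riemann--Roch and Clifford's theorem on a general member of $|H|$ give $h^0(S,H)\le1+\max\{s-\alpha/2,\,s/2+1\}$. For $n=3$, \eqref{mu} yields $\mu\le\max\{2s+e+13,\,2e+17\}$. Since $h^0(N_{C/S})=g-1+d-e$ and $d\ge18$,
\[ \dim B\le g+d+\max\{2s+12,\,d-2\}\le 2d+g+6\le 4d-3 .\]
For $n=2$ the bound drops by at least $3$.
\end{proof}

The next construction will be used three times. Let $\Sigma$ be $\PP^2$ or a smooth quadric, let $J$ be a family of curves in $\Sigma$, and let $C$ be a general member. A section $f\in H^0(C,kH)$ lifts $C$ to the total space of $\OO_\Sigma(k)$, which we compactify to a $\PP^1$-bundle. The normal bundle of the lift is an extension
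\[ 0\to\OO_C(kH)\to N_f\to N_{C/\Sigma}\to0 \]
whose class is linear in $f$, and $N_{C/\Sigma}$ is non-special. Every $f$ extends to the nearby members of $J$, so the coboundary vanishes on $TJ$. We obtain maps, linear in $f$,
\begin{equation}\label{phi}
\phi_f:H^0(N_{C/\Sigma})/TJ\to H^1(C,kH),\qquad \operatorname{coker}\phi_f=H^1(N_f).
\end{equation}

\begin{prop}\label{basic}
Let $C$ be a general curve of a component $\ZZ$ of $\HH_{d,g,3}$. Then
\begin{enumerate}
\item[(i)] $H^1(N)=0$ and $\dim\ZZ=4d$, and $C$ lies on no quadric;
\item[(ii)] $C$ is linearly normal;
\item[(iii)] $H^1(C,3H)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) We have $\dim\ZZ\ge\chi(N)=4d$, so $H^1(N)=0$ by Lemmas \ref{obst} and \ref{bound}. Curves on quadrics depend on at most $2d+g+8<4d$ parameters.

(ii) Let $J$ be the family of nodal plane curves obtained by projecting from a fixed point. The pairs $(C,f)$ with $C\in J$ general and $f\in H^0(H)$ form an irreducible family containing a dense subset of $\ZZ$. Hence $\dim J=4d-h^0(H)$. Since $h^0(N_{C/\PP^2})=3d+g-1$, both sides of \eqref{phi}, with $k=1$, have dimension $h^1(H)$. This is positive by \eqref{range}.

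Suppose $h^0(H)\ge5$. The equation $\det\phi_f=0$ then defines a $(4d-1)$-dimensional family of non-degenerate curves with $H^1(N)\ne0$. This condition is projectively invariant, so it defines a hypersurface in the Grassmannian of $4$-dimensional subspaces of $H^0(H)$. Embed $C$ in $\PP^4$ by a general $5$-dimensional subspace. By Lemmas \ref{obst} and \ref{bound}, there is a hypersurface $Y\subset\PP^4$ such that the projection of $C$ from a general $y\in Y$ lies on a quadric, or on a rational scroll with $s\ge3$ and $a=4$.

In the first case $y$ is a singular point of a quadric containing $C\subset\PP^4$. As $d\ge7$, these quadrics form at most a net. Each is singular along at most a line, and the general one is singular only on the base locus. So the singular points fill a set of dimension at most $2$, a contradiction.

In the second case $8d-16s=C^2\ge4d-2$, so $d\ge12$ and $g\ge10$. The curve is not hyperelliptic, since $H$ is special and very ample. Its base-point-free pencils $g^1_4$ therefore depend on at most $h^0(2g^1_4)-3\le1$ parameters, by Clifford's theorem. If the general divisor of such a pencil is not collinear in $\PP^4$, the centres from which all its divisors become collinear lie on a line. So for general $y$ the divisors of the pencil cut by the rulings are already collinear in $\PP^4$. There are only finitely many such pencils, because a general secant is not a trisecant. Hence $S\to\PP^3$ is the projection of a morphism $S\to\PP^4$ from a point outside the image. Projecting from a general point instead, we find that $\ZZ$ itself satisfies (i) of Lemma \ref{bound}, a contradiction.

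(iii) Now $\dim J=4d-4$, and the source of \eqref{phi} has dimension $g-d+3$. Take $k=3$, and suppose that $\tau$ is a non-zero linear form on $H^1(3H)$. The sections $f$ with $\tau\circ\phi_f=0$ form a space of dimension at least $(3d-g+2)-(g-d+3)\ge17$. They give a family of dimension at least $4d+13$ with $H^1(N_f)\neq0$, in which the general $f$ is not a ternary cubic form.

Lemma \ref{obst} gives a surface $S$ with $\deg N_{C/S}\ge4d+12$. As this exceeds $3d$, the map $N_{C/S}\to N_{C/\PP^2}$ is non-zero, so $S\to\PP^2$ is generically finite. By Lemma \ref{bound} applied to $J$, it is birational.

Let $\nu$ be the number of nodes of the plane curve at whose two preimages $f$ takes different values. Then $\nu>0$, because $f$ is not a cubic form. These nodes are blown up in $S$, so
\[ 32\le -K\cdot C\le 3d-2\nu . \]
Thus $d\ge12$ and $\nu\le2(d-6)+1$. By the residue theorem the $\nu$ nodes impose dependent conditions on curves of degree $d-6$. But if at most $2m+1$ points impose dependent conditions in degree $m$, then $m+2$ of them are collinear \cite[Proposition 1]{EGH}. So $d-4$ nodes are collinear, contradicting B\'ezout's theorem.
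\end{proof}

\section{Generality of the plane section}

In this section $B$ is the family given by a component $\ZZ$ of $\HH_{d,g,3}$, and $C$ is a general member. Thus $TB=H^0(N)$, and $V=H^0(C,H)$ is the space of linear forms. We prove that $H^0(N(-3H))=0$, by showing that a non-zero section would produce a surface that cannot exist.

Let $\Pi=\{x=0\}$ be a plane transverse to $C$, and let $\Gamma=C\cap\Pi$. For $p\in\Gamma$ we identify $N_p$ with $T_p\Pi$. The deformations that fix $\Gamma$ are those in $xH^0(N(-H))$. Given $\widetilde B$ and $M$ as in Section 1, we say that a tangent vector to $\widetilde B$ \emph{fixes $M$ along $\Gamma$} if it fixes, to first order, both $\Gamma$ and the lines $M_p\subset T_p\Pi$.

\begin{lem}\label{canonical}
Suppose $H^0(N(-3H))\ne0$. Then there are $\widetilde B\to B$ and $M\subset N$, with $H^0(M(-3H))\neq0$, such that the following holds at a general point. For $\sigma\in H^0(M(-3H))$ and general $x_0,x_1,x_2\in V$, the vector $x_0x_1x_2\sigma$ has a lift to $T\widetilde B$ that fixes $M$ along each of the three plane sections.
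\end{lem}
\begin{proof}
Let $\LL$ be a line bundle on the family. Set $U=H^0(N\otimes\LL^{-1})$, and let $\overline U$ be its image in $\bigoplus_{p\in\Gamma}T_p\Pi\otimes\LL_p^{-1}$. Call $\LL$ \emph{admissible} if $H^0(\LL(-3H))\ne0$, $U\ne0$, and, for general $C$ and $\Pi$, the space $\overline U$ is constant in suitable trivializations of the lines $\LL_p$ as $C$ moves with $\Gamma$ fixed.

The bundle $\OO(3H)$ is admissible. Indeed, by Serre duality $\overline U$ is then the annihilator of the image of $H^0(N)\to N|_\Gamma$. This is the conormal space at $\Gamma$ to the variety of plane sections, and so it depends only on $\Gamma$.

Choose an admissible $\LL$ of maximal degree, and put $D=\det(N\otimes\LL^{-1})$. Then $D\subset\omega(-2H)$, and Proposition \ref{basic} gives
\begin{equation}\label{van} H^0(N\otimes\LL^{-1}(-H))=0,\qquad H^0(D(-H))=0 . \end{equation}
In particular $U\cong\overline U$. If $U$ generates a subsheaf of rank one, take $\widetilde B=B$ and let $M$ be the saturation of the image of $U\otimes\LL$. Each $M_p$ is determined by $\overline U$, and we are done. So assume that the rank is two.

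Let $V_p\subset V$ be the space of forms vanishing at $p$, and set $\EE=\Omega_{\PP^3}(2)|_C$. The bundle $\EE$ has fibres $\bigwedge^2V/\bigwedge^2V_p$, and it is also isomorphic to the bundle with fibres $(\bigwedge^2V_p)^*$. Put $U'=\operatorname{Hom}(\EE,N\otimes\LL^{-1})$.

\smallskip
\noindent CASE 1: $U'\ne0$.

Choose coordinates with $\Pi=\{x_0=0\}$. An element $\varphi\in U'$ is a skew collection $u_{ij}\in U$ satisfying the Koszul relations, which reduce to
\[ x_0u_{ij}=x_iu_{0j}-x_ju_{0i}. \]
It is thus the same as a triple $u_{01},u_{02},u_{03}\in U$ whose restrictions to $\Gamma$ have the form $x_i\overline\varphi$. Up to sign, $\overline\varphi(p)$ is the value of $\varphi$ on $x_0\in V_p=\EE(-H)_p$. So $\varphi\mapsto\overline\varphi$ identifies $U'$ with
\[ \{\overline\varphi:\ V\cdot\overline\varphi\subset\overline U\}, \]
and this space is constant when $\overline U$ is.

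Since $\bigwedge^2\EE=T_{\PP^3}|_C$ and $T_{\PP^3}(-1)$ is globally generated, \eqref{van} shows that $\bigwedge^2\varphi=0$. In a linear space of maps of rank at most one, the non-zero elements have generically a common image or a common kernel. A common image defines a line subbundle $M\supset\LL$ whose fibres along $\Gamma$ are determined by the $\overline\varphi$, and we are done as before.

A common kernel defines a quotient line bundle $R$ of $\EE$, and then $U'=H^0(N\otimes\LL^{-1}\otimes R^{-1})$. The bundle $R$ is globally generated. It is non-trivial because the spaces $\bigwedge^2V_p$ span $\bigwedge^2V$. For general $\Pi$, the image of $x_0$ trivializes $R(-H)$ along $\Gamma$. Hence $\LL\otimes R$ is admissible, contrary to maximality.

\smallskip
\noindent CASE 2: $U'=0$.

Trivialize the vector bundle with fibres $U$ near the given point of $B$. Let $u\in U$, $w\in H^0(N(-H))$, $x\in V$ and $x(p)=0$. Represent normal vectors by their $y$-components in coordinates $z,y_1,y_2$. The representative of $u$ in $T_p\Pi$ is $u-(dx(u)/dx(\zeta))\zeta$, where $\zeta$ is the tangent vector to the curve. Differentiating, we see that the rotation of the line spanned by $u(p)$ in $T_p\Pi$, under the deformation $xw$, is measured by
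\begin{equation}\label{theta}
\Theta(x,w,u)(p)=u\wedge\big(\partial_{xw}u-dx(u)\,w\big)\in D_p .
\end{equation}
For fixed $u$ and $w$, this is a regular section of $D\boxtimes\OO(1)$ on the whole incidence variety $\{(p,[x]):x(p)=0\}$. By admissibility, for general $x$ there is a traceless endomorphism $\Phi(x,w)$ of $U$ such that
\begin{equation}\label{Phi}
\Theta(x,w,u)+u\wedge\Phi(x,w)u=0\quad\text{on }\Gamma,\ \text{for all }u\in U.
\end{equation}

We claim that $\Phi$ is unique and bilinear. By \eqref{van}, $H^0(D)$ injects into $H^0(D|_\Gamma)$ for \emph{every} plane. It therefore defines a trivial subbundle of the bundle on the dual projective space with fibres $H^0(D|_\Gamma)$. After twisting by $\OO(1)$, the section $\Theta$ lies in this subbundle generically, hence everywhere. So $u\wedge\Phi(x,w)u\in H^0(D)$ is uniquely determined and is linear in $x$ and in $w$. Since $U$ has rank two, an endomorphism $\Phi$ with $u\wedge\Phi u=0$ for all $u$ is scalar. The claim follows.

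Now fix $w\in H^0(N(-2H))$, and define a linear map $A:\bigwedge^2V\to\operatorname{End}U$ by
\[ A(x\wedge x')=\Phi(x,x'w)-\Phi(x',xw). \]
If $x,x'\in V_p$, the two corresponding values of \eqref{theta} at $p$ coincide. Thus $u\wedge A(\ell)u$ vanishes at $p$ for all $u\in U$ and $\ell\in\bigwedge^2V_p$. For general $p$, evaluation of $U$ at $p$ is surjective, so
\[ (A(\ell)u)(p)=\lambda_p(\ell)\,u(p) \]
for a linear form $\lambda_p$ on $\bigwedge^2V_p$. The number $\lambda_p(\ell)$ is an eigenvalue of $A(\ell)$, so it is locally bounded. Hence $\lambda$ is a regular section of $\EE$.

Since $C$ is linearly normal and lies on no quadric, $H^0(\EE)=\ker(V\otimes V\to H^0(2H))$ has dimension $6$. Therefore $\lambda$ comes from a linear form on $\bigwedge^2V$. For each $u$, the map $\ell\mapsto (A(\ell)-\lambda(\ell))u$ then defines an element of $U'=0$. So $A(\ell)$ is scalar and traceless, and $A=0$.

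Let $\widetilde B$ be a small open subset of the total space of the bundle $U$, and let $M$ be the saturation of $u:\LL\to N$. Since $A=0$,
\[ \Phi(x_0,x_1x_2\sigma)=\Phi(x_1,x_0x_2\sigma)=\Phi(x_2,x_0x_1\sigma). \]
Call this endomorphism $\Phi$. By \eqref{Phi}, $(x_0x_1x_2\sigma,\Phi u)$ is the required lift.
\end{proof}

\begin{lem}\label{surface}
If $H^0(N(-3H))\neq0$, then $C$ lies on a surface $S$ as in Lemma \ref{leaf} with $H^0(N_{C/S}(-3H))\ne0$.
\end{lem}
\begin{proof}
Take $\widetilde B$ and $M$ from Lemma \ref{canonical}, and choose $0\neq\sigma\in H^0(M(-3H))$. For a product $G$ of three general linear forms, let $v_G\in\FF$ be the lift of $G\sigma$ given there. At a zero of $G$ on $C$, take for $z$ an equation of the corresponding plane. Then $v_G(y_1)$ and $v_G(\theta)$ both vanish at that point. By \eqref{curv}, $c(v_G,w)$ is divisible by $G$ for every $w\in\FF$. As $\deg N/M\le d+2g-2<6d$, it follows that $c(v_G,v_{G'})=0$ for general $G,G'$.

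Fix a general $G$, choose $\sigma$ and $v_G$ algebraically, and set
\[ \eta=v_G(\theta)/v_G(y_1),\qquad \psi(w)=w(\theta)-\eta\,w(y_1),\qquad \FF'=\ker(\psi|_\FF). \]
We have $c(v_G,w)=-v_G(y_1)\psi(w)$. So $\FF'$ contains the general $v_{G'}$, and its image in $H^0(M)$ contains $\operatorname{Sym}^3V\cdot\sigma$. Moreover $(N/M)(-3H)\subset\omega(-2H)$, so $\psi$ has rank at most $t=h^1(2H)$.

The base-point-free pencil trick and Proposition \ref{basic} give $2t\le h^1(H)=g-d+3$. Since $\FF\to H^0(M)$ is surjective, the image of $\FF'$ has dimension at least
\[ 3d-g+1-t\ge t+2. \]
For local sections $v,w$ of $\FF'$, formula \eqref{curv} gives $[v,w]\in\FF$, and
\[ \psi([v,w])=v(\eta)w(y_1)-w(\eta)v(y_1). \]
These determinants span a space of dimension at most $t$, so they vanish by Lemma \ref{hopf}. Thus $\FF'$ is involutive, and Lemma \ref{leaf} applies.
\end{proof}

\begin{thm}\label{section}
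The general curve of every component of $\HH_{d,g,3}$ satisfies $H^1(N(-H))=0$. In particular, every component dominates the space of $d$ points in a plane.
\end{thm}
\begin{proof}
Suppose not. By \eqref{dual} and Lemma \ref{surface} there is a surface $S$ with $N_{C/S}\supset\OO_C(3H)$. This bundle is non-special by Proposition \ref{basic}. The curve $C$ is smooth on $S$ and $H^1(S,-3H)=0$, so $C-3H$ is effective. In particular $H^0(S,H-C)=0$, and $h^0(S,H)=4$ by linear normality. Hence $S\ne\PP^2$. By Lemma \ref{bound}(ii), $S$ is not a scroll. So $K+H$ is nef.

Set $e=(K+H)\cdot C\ge3\alpha$. Since $C^2\ge3d$, we have $K\cdot C\le d-20$, that is $d\ge e/2+10$. Then \eqref{count} gives
\begin{equation}\label{lower}
\mu\ge 4d-g+1+K\cdot C\ge d+e+10\ge\tfrac92\alpha+20 .
\end{equation}
If $S$ is ruled, \eqref{mu} gives $\mu\le25+4\alpha-2s$. As $\alpha\ge0$, this forces $s=2$. But a quadric has $\alpha=-2$.

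So $S$ is not ruled. The canonical class of its minimal model is nef, and the total transform of each blown-up point has positive $H$-degree. Hence $-K^2\le K\cdot H=\alpha-s$. Also $h^2(S,H)=0$, because $(K-H)\cdot C<0$. Riemann--Roch and $h^0(S,H)=4$ now give $\chi\le4+\alpha/2-s$.

On a blow-up of $S$ resolving the Gauss map, let $\check H$ be the pull-back of the hyperplane class of the dual space. A normal displacement of $S$ is a section of $H+\check H$, and it also gives a section of $K+4H$. Therefore
\[ \mu\le h^0(K+4H)=\chi+2\alpha+6s\le4+\tfrac52\alpha+5s, \]
and by \eqref{lower} we get $2\alpha\le5s-16$.

On the other hand, Riemann--Hurwitz for a plane section gives $H\cdot\check H\le\alpha+2s$. Each of the $\check H^2$ tangent planes in a general pencil gives a singular member of the pencil on $S$, so the Zeuthen--Segre formula gives $\check H^2\le12\chi-K^2+s+2\alpha$. Thus
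\[ (H+\check H)^2\le 6s+4\alpha+12\chi-K^2\le 11\alpha-7s+48 .\]
As $S$ is not ruled, Clifford's theorem applies on a general member of $|H+\check H|$ and gives
\[ \mu\le \tfrac12(H+\check H)^2+2\le\tfrac{11}2\alpha-\tfrac72s+26 .\]
With \eqref{lower} this yields $2\alpha\ge7s-12$, a contradiction.
\end{proof}

\section{Specialization to a quadric}

Let $Q\subset\PP^3$ be the quadric $x_1^2+x_2^2+x_3^2=x_0^2$, and let $X$ be the total space of $\OO_Q(2)$, so that $K_X=-4H$. In this section we specialize a component of $\HH_{d,g,3}$ to a family of curves in $X$, and then show that its projection to $Q$ fills a Severi variety.

\begin{prop}\label{degen}
Let $\ZZ$ be a component of $\HH_{d,g,3}$. There is a family $\mathcal Y$ of curves in $X$, of dimension $4d$, whose general member satisfies $H^1(N(-H))=0$, and whose projection $C\to Q\subset\PP^3$ is birational onto its image and is a limit of members of $\ZZ$.
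\end{prop}
\begin{proof}
In $\PP(1,1,1,1,2)$, with last coordinate $\xi$, consider the hypersurfaces
\[ X_{\varepsilon,\kappa}:\quad x_1^2+x_2^2+x_3^2=\kappa x_0^2+\varepsilon\xi , \]
with the vertex $(0:0:0:0:1)$ removed. For $\varepsilon\ne0$ projection identifies $X_{\varepsilon,\kappa}$ with $\PP^3$, while $X_{0,1}=X$. The surfaces $\Pi_\varepsilon=X_{\varepsilon,\kappa}\cap\{x_0=0\}$ do not depend on $\kappa$, and they form a smooth family with irreducible fibres. So the space $\mathcal G$ of pairs $(\varepsilon,\Gamma)$, where $\Gamma\subset\Pi_\varepsilon$ consists of $d$ distinct points, is irreducible.

Let $\mathcal C$ be the open subset of the Chow variety formed by the $1$-cycles that avoid the vertex and meet $x_0=0$ transversally in $d$ points. Let $\mathcal W\subset\mathbb A^2\times\mathcal C$ be the closure of the set of triples $(\varepsilon,\kappa,C)$ with $\varepsilon\neq0$ and $C\subset X_{\varepsilon,\kappa}$ a smooth member of $\ZZ$. It is irreducible of dimension $4d+2$, and $\mathcal W\to\mathcal G$ is dominant by Theorem \ref{section}.

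Rescaling $x_0$ preserves $\mathcal W$ and the fibres of this map. It specializes $(\varepsilon,\kappa,C)$ to $(\varepsilon,0,\text{the cone over }\Gamma)$. So $\mathcal W$ contains this point for general $(\varepsilon,\Gamma)$, and hence for all of them. Thus $\mathcal W\to\mathcal G$ is surjective. Consequently some component $\mathcal W_0$ of $\mathcal W\cap\{\varepsilon=0\}$, of dimension $4d+1$, dominates the space of $d$ points in $\Pi_0$.

We claim that a family of cycles of $\mathcal C$ in a fixed $X_{0,\kappa}$, whose intersection with $\Pi_0$ is general, has dimension at most $4d$. If $\kappa=0$ we first resolve the quadric cone. The resulting threefold still has canonical class $-4H$, and no component of a cycle lies in the singular line of $X_{0,0}$, whose closure contains the vertex.

The cycles are reduced. Let $C_i$ be the normalization of a component of a general cycle, $d_i$ its degree, and $N_i$ its normal sheaf modulo torsion. The tangent space to the family of the $C_i$ injects into $H^0(N_i)$ by \cite{AC}. It surjects onto the restriction of $N_i$ to $x_0=0$ by generic smoothness. By duality,
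\[ x_0:H^0(N_i^*\otimes\omega_{C_i})\to H^0(N_i^*\otimes\omega_{C_i}(H)) \]
is bijective. The first space is then stable under multiplication by a non-constant function $x/x_0$, so both spaces vanish. Hence $H^1(N_i(-H))=0$ and $h^0(N_i)\le4d_i$, with equality only for an immersion. This proves the claim.

It follows that $\kappa$ is not identically zero on $\mathcal W_0$. By rescaling, the slice $\kappa=1$ has a component $\mathcal Y$ of dimension $4d$ with general intersection with $\Pi_0$. Equality holds in the count above, so the $C_i$ are immersed and move independently in complete families. As $H^1(N_i(-H))=0$, the sections of the $N_i$ separate any two points with the same image. A meeting of two branches in a threefold is then a condition of codimension one, so the general cycle is a disjoint union of smooth curves.

This cycle is connected, being a limit of connected cycles. It is therefore a smooth irreducible curve $C$. In the normalization of a one-parameter family of members of $\ZZ$ tending to $C$, the special fibre is reduced, and it is finite and birational over $C$. So it equals $C$, which thus has genus $g$ and is a limit as a map. Finally, the $d$ general points of $C\cap\Pi_0$ have distinct images in $Q$, so the projection is birational.
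\end{proof}

Let $J$ be the family of projections to $Q$ of the members of $\mathcal Y$.

\begin{lem}\label{nodal}
The general member of $J$ is an immersion with nodal image, no two nodes lie on a ruling, and both projections $C\to\PP^1$ are simply branched.
\end{lem}
\begin{proof}
Since $H^1(N(-H))=0$, the map $T\mathcal Y=H^0(N)\to N|_\Delta$ is surjective for every effective divisor $\Delta$ contained in a plane section. Each excluded configuration is a condition on the jets along such a divisor. One takes $2p$ for a non-immersed point, $p_1+p_2+p_3$ for a triple point, $2p_1+2p_2$ for two tangent branches, and a fibre of $C\to\PP^1$ in the remaining cases. So each occurs in its expected codimension, which is positive.
\end{proof}

\begin{prop}\label{fill}
The general member of $J$ has $H^1(C,2H)=0$, and $\dim J=2d+g-1$.
\end{prop}
\begin{proof}
The family $\mathcal Y$ is a component of the space of maps to $X$. As in Proposition \ref{basic}(ii), we get $\dim J=4d-h^0(2H)=2d+g-1-t$, where $t=h^1(2H)$. Suppose $t>0$.

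Both sides of \eqref{phi}, with $k=2$, have dimension $t$. The hypersurface $\det\phi_f=0$ in $H^0(C,2H)$ has dimension $2d-g+t\ge10$, whereas $h^0(Q,2H)=9$. We obtain a family $B$ of dimension $4d-1$, dominating $J$, with $H^1(N_f)\ne0$ and $f\notin H^0(Q,2H)$.

Let $M$ and $\widetilde S$ be the subbundle and the surface given by Lemma \ref{obst}. Since $\deg N_{C/\widetilde S}\ge4d-2>2d$, the map $N_{C/\widetilde S}\to N_{C/Q}$ is non-zero, and $\widetilde S\to Q$ is generically finite. The image of $C$ in $\widetilde S$ is nodal; let $\delta$ be its number of nodes.

\smallskip
\noindent STEP 1: $\delta\ge2$.

Write $M=N_{C/\widetilde S}(Z)$ and $m=h^1(N_f/M)=h^0(M(-4H))\ge1$. Both $M$ and $N_{C/\widetilde S}$ are non-special, and $h^0(M)+h^0(N_f/M)=4d+m$. So Lemma \ref{obst} gives $\deg Z\le m+1$. Hence some non-zero $\sigma\in H^0(M(-4H))$ vanishes on all of $Z$ except a subdivisor of degree at most $2$.

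Suppose $\delta\le1$, and let $S'$ be the blow-up of $\widetilde S$ at the node, if there is one. The two preimages of the node have the same image in $Q$. So the sum of these points and the remaining subdivisor imposes at most three conditions on linear forms. Multiplying $\sigma$ by a suitable linear form, we get
\[ 0\neq\sigma'\in H^0(N_{C/S'}(-3H)). \]
As $H^1(S',-3H)=0$, this extends to a section of $C-3H$ on $S'$.

Any $f_0\in H^0(C,2H)$ lifts $C$ to the total space of $\OO_{S'}(2H)$, with a normal bundle $N'\subset N_{f_0}$ that is an extension of $N_{C/S'}$ by $\OO_C(2H)$. Up to sign, the extension class is the restriction to $C$ of the coboundary of $f_0$ in $H^1(S',2H-C)$. Its product with $\sigma'$ thus comes from $H^1(S',-H)=0$. So $\sigma'$ lifts to $N'(-3H)$, and $H^0(N_{f_0}(-3H))\neq0$ for every $f_0$. By \eqref{dual}, this contradicts Proposition \ref{degen}.

\smallskip
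\noindent STEP 2: $\widetilde S\to Q$ is birational.

The fibre coordinate of $X$ is a rational section of $2H$ on $\widetilde S$. Let $P$ be its polar divisor, which is disjoint from $C$, and set $L=2H+P$. Then $L$ is big and base-point-free, it has degree zero on each component of $P$, and $L\cdot C=2d$. The anticanonical class of the $\PP^1$-bundle compactifying $X$ pulls back to $2L$.

Let $S$ be obtained by successively contracting $(-1)$-curves of $L$-degree zero. Since $\widetilde S$ is a minimal resolution, only components of $P$ are contracted, so nothing changes near $C$. We keep the names $C,L,P$ on $S$, and we set $\ell=L^2$, $\beta=L\cdot(K+L)$ and $E=C-2L$. Normal displacements give
\begin{equation}\label{mu2} \mu\le h^0(K+2L)=\chi+\ell+\beta . \end{equation}
As $h^0(N_{C/S})=\frac12C\cdot(C-K)-\delta$, inequality \eqref{count} and Riemann--Roch yield
\[ 4d-1\le 4d+\chi(E)-\delta . \]
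So $\chi(E)\ge1$. From $K\cdot C\le-18$ and $C^2\ge4d-2$ we see that $S$ is ruled and that $(K-E)\cdot C<0$. Hence $h^2(E)=0$, and \emph{$E$ is effective}.

Consider the Stein factorization of either map $\widetilde S\to\PP^1$. A general connected fibre $F$ has $C\cdot F\ge2L\cdot F\ge2$. Since $C\to\PP^1$ is simply branched, the finite part of the factorization is trivial. So the two pencils have irreducible general members. Let $A_1,A_2$ be their images on $S$, and put $n=A_1\cdot A_2$. Then
\[ L=2A_1+2A_2+P,\qquad h^0(A_i)\le A_i^2+2,\qquad \deg(\widetilde S\to Q)\le n . \]
The first equality excludes the exceptions in Lemma \ref{adj}, so $K+L$ is nef. By \eqref{count},
\begin{equation}\label{mu3} \mu\ge 2d-g+(K+L)\cdot C\ge 9+2\beta . \end{equation}
Together with \eqref{mu2}, this gives $\ell\ge\beta+8$.

Suppose first that $(K+L)^2=0$ and $K+L\not\equiv0$. By the base-point-free theorem, $K+L$ defines a fibration whose general fibre $F$ is rational with $L\cdot F=2$. On $\widetilde S$ this forces $H\cdot F=1$, so $F$ maps isomorphically onto a ruling. It is then a whole member of one of the two pencils, and $\widetilde S\to Q$ is birational.

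Otherwise $K+L$ is big or numerically trivial. A nef and big divisor $A$ on a surface satisfies $h^0(A)\le A^2+2$ \cite{F}, so in both cases
\[ (K+L)^2\ge h^0(K+L)-2=\beta/2-1-q. \]
This means $-2K^2\le3\beta-2\ell+2+2q$. We now count parameters. The surface in $X$ is determined by $S$, the divisor $P$, two rational maps to $\PP^1$, and a section of $L$.
\begin{itemize}
\item The surface $S$, with its automorphisms subtracted, contributes at most $10-10q-2K^2$.
\item The divisor $P$ has negative definite support, so it does not move.
\item The two maps contribute at most $2q+2(A_1^2+A_2^2)+6\le2q+\ell/2-4n+6$, because $\ell=2L\cdot(A_1+A_2)\ge4(A_1+A_2)^2$.
\item As $\ell>\beta$, the bundle $L$ is non-special on a general member of $|L|$. So the section contributes $h^0(L)\le1+\ell-\beta/2$.
\end{itemize}
The sum gives $\mu\le19+\frac52\beta-\frac12\ell-4n$. By \eqref{mu3}, $4n\le10-\frac12(\ell-\beta)\le6$. Hence $n=1$.

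\smallskip
\noindent STEP 3: the contradiction.

By Step 2, $f=G/G_0$ for coprime forms $G,G_0$ on $Q$, with $G\sim G_0+2H$ and $G_0$ non-constant. Let $\overline C\subset Q$ be the image of $C$. The class $\overline C-2G$ is the image of $E$, so it is effective, and $\overline C\cdot G_0\ge2G\cdot G_0$.

On the other hand $G/G_0$ is regular on each branch of $\overline C$. So the intersection scheme of a branch with $G_0$ is contained in $G\cap G_0$. As $\overline C$ is nodal, this gives $\overline C\cdot G_0\le2G\cdot G_0$, and equality must hold. Every point of $G\cap G_0$ is therefore a node of $\overline C$, and the scheme $G\cap G_0$ lies on both branches, so it is reduced.

If $G_0$ is a union of rulings of one family, each of them meets $G$ in two nodes, contrary to Lemma \ref{nodal}. Otherwise $G_0$ is ample, and so $\overline C\sim2G$. Then $\widetilde S$ is the blow-up of $G\cap G_0$, and $C\sim2L$. Hence $\deg N_{C/\widetilde S}=4d-2\delta\le4d-4$ by Step 1, again a contradiction. Thus $t=0$.
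\end{proof}

\section{Irreducibility of $\HH_{d,g,3}$ for $g\le 2d-9$}

In this section we work in the stack $\overline{\mathcal M}=\overline{\mathcal M}_g(\PP^3,d)$ of stable maps. For $a+b=d$, let $V_{a,b}\subset\overline{\mathcal M}$ be the closure of the locus of maps from smooth curves that are birational onto a curve of type $(a,b)$ on $Q$. When non-empty, it has dimension $2d+g-1$ and its general member has nodal image. By Tyomkin's theorem \cite{T}, it is irreducible. Since $g\ge d-2$, it is empty unless $a,b\ge3$.

\begin{lem}\label{connect}
There is a component of $\overline{\mathcal M}$ that contains every $V_{a,b}$ with $a,b\ge3$, and no other component contains any of them.
\end{lem}
\begin{proof}
An immersion of a connected nodal curve in $Q$ has normal bundle $\omega(2H)$. This has no $H^1$, even after tensoring with the ideal of a node, so the map can be smoothed in $Q$. If moreover $H^1(2H)=0$, the map is a smooth point of $\overline{\mathcal M}$. The vanishing of $H^1(2H)$ is preserved when a line is attached at $k\le3$ points, since $H^1(\OO_{\PP^1}(2-k))=0$.

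Let $a,b\ge3$ with $a+b=d-1$. Start with the normalization of a nodal curve of type $(3,3)$ and any genus from $0$ to $4$, on which $2H$ is non-special. Attach a general ruling at one, two or three points and smooth; do this $d-7$ times. In this way we reach type $(a,b)$ and any genus up to $2d-10$. So there is a birational immersion $C'\to Q$ of type $(a,b)$ and genus $g-1$ with $H^1(2H)=0$.

Attach to $C'$ the secant line through a variable pair of its points. This gives an irreducible family in $\overline{\mathcal M}$. Taking the line to be a general ruling of either system, we obtain a point of $V_{a+1,b}$ and a point of $V_{a,b+1}$, both smooth points of $\overline{\mathcal M}$. Hence each of these two varieties lies on a unique component, namely the one containing the family. The lemma follows by varying $a$.
\end{proof}

We now drop the assumption \eqref{range}.

\begin{thm}\label{main}
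For $0\le g\le2d-9$, the Hilbert scheme $\HH_{d,g,3}$ is irreducible and generically smooth of dimension $4d$. For every $d\ge9$, the Hilbert scheme $\HH_{d,2d-8,3}$ is reducible.
\end{thm}
\begin{proof}
Gruson and Peskine \cite{GP} construct, for $0\le g\le d(d-3)/6+1$, a smooth connected curve of degree $d$ and genus $g$ on an irreducible cubic or quartic surface. This range includes $g\le2d-9$, so $\HH_{d,g,3}$ is non-empty.

If $g\le d-3$, it is irreducible by \cite{E}, and its general curve is non-special, hence unobstructed. Otherwise \eqref{range} holds. Every component $\ZZ$ is generically smooth of dimension $4d$ by Proposition \ref{basic}, and its closure in $\overline{\mathcal M}$ is a component of $\overline{\mathcal M}$. By Propositions \ref{degen} and \ref{fill}, this closure contains a $(2d+g-1)$-dimensional subvariety of some $V_{a,b}$, hence all of $V_{a,b}$. By Lemma \ref{connect} there is only one such component.

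Now let $g=2d-8$ and $d\ge9$. A smooth curve of type $(3,d-3)$ on a smooth quadric has $H^1(2H)=0$, hence $H^1(N)=0$. These curves depend on $(4d-9)+9=4d$ parameters, so they fill a component, all of whose members lie on quadrics. Since $2d-8\le d(d-3)/6+1$, there is also a curve on an irreducible cubic or quartic surface. By B\'ezout's theorem it lies on no quadric, so it belongs to another component.
\end{proof}

Keem, Kim and Lopez \cite{KKL} ask for sharp lower bounds on the number of moduli of a component of $\HH_{d,g,3}$. Sernesi \cite{Se} constructs a component with $\min\{3g-3,4d-15\}$ moduli for $d\ge9$ and $d-3\le g\le3d-18$. Theorem \ref{main} therefore determines this number throughout our range.

\begin{cor}
If $d\ge9$ and $d-3\le g\le2d-9$, then $\pi(\HH_{d,g,3})$ is irreducible of dimension $\min\{3g-3,\,4d-15\}$.
\end{cor}

\end{document}
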